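\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\lk}{\overline{\kappa}}
\newcommand{\eps}{\varepsilon}

\title[Symplectic log Kodaira dimension $-\infty$ and K\"ahler pairs]{Symplectic log Kodaira dimension $-\infty$, K\"ahler pairs and del Pezzo orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

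\begin{abstract}
Let $D$ be a symplectic divisor in a closed symplectic $4$-manifold $(X,\omega)$ with $[\omega]\cdot(K_\omega+[D])\le 0$. We prove that $D$ is holomorphic for an integrable complex structure compatible with $\omega$. The divisor need not be connected, and neither $\omega$ nor $D$ is deformed. This answers a question of Li and Ning. It follows that in symplectic log Kodaira dimension $-\infty$ the divisor complement is always dominated by affine lines. It also follows that a symplectic rational homology projective plane with $c_1\cdot[\omega]>0$ is homeomorphic to a log del Pezzo surface with the same singularities. The main step is to find an exceptional sphere that meets the divisor at most twice. For this we combine Seiberg--Witten theory with a Lefschetz-type property of branched covers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a closed symplectic $4$-manifold, one inequality between the symplectic class and the canonical class $K_\omega=-c_1(X,\omega)$ is enough to force the manifold to be algebraic. The first half of the following statement is due to Liu and Ohta--Ono. For the second half, see \cite[Proposition 1.10]{LN1}.

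\begin{theorem}[\cite{Liu,OO,LN1}]\label{thm:absolute}
If $[\omega]\cdot K_\omega<0$, then $X$ is rational or ruled, and $\omega$ is a K\"ahler form.
\end{theorem}

This paper concerns the same phenomenon in the presence of a divisor.

\begin{definition}
A \textbf{symplectic divisor} $D\subseteq(X,\omega)$ is a non-empty finite union of closed connected embedded symplectic surfaces which cross positively and $\omega$-orthogonally. The triple $(X,\omega,D)$ is a \textbf{K\"ahler pair} if all components of $D$ are holomorphic for some integrable $\omega$-compatible complex structure.
\end{definition}

Following Li--Zhang \cite{LZ1}, Li and Ning \cite{LN1} regard the inequality $[\omega]\cdot(K_\omega+[D])<0$ as the symplectic form of log Kodaira dimension $-\infty$. Assume this inequality, and assume that $D$ is connected or that $X$ is irrational ruled. They prove that $X\setminus D$ is then symplectic affine-ruled, and that $(X,\omega,D)$ can be \emph{deformed} to a K\"ahler pair \cite[Theorems 1.7 and 1.8]{LN1}. They ask for the following stronger conclusion.

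\begin{question}[{\cite[Question 1.11]{LN1}}]\label{q:main}
Does $[\omega]\cdot(K_\omega+[D])<0$ imply that $(X,\omega,D)$ is a K\"ahler pair?
\end{question}

For connected divisors in rational manifolds, they verify this when $b_2(X)\le2$. In the sequel \cite{LN2} they verify it for a family of disconnected divisors. These consist of three strings with the numerical type of a resolved weighted projective plane, subject to an additional area condition. In the log Calabi--Yau case $[D]=-K_\omega$, Li and Mak \cite{LM1,LM2} proved that each deformation class of connected divisors contains a K\"ahler pair.

\subsection{Symplectic log Kodaira dimension \texorpdfstring{$-\infty$}{-infinity} and K\"ahler pairs}

We answer Question \ref{q:main} in general, and we include the case of equality.

\begin{theorem}\label{thm:main}
Let $D\subseteq(X,\omega)$ be a symplectic divisor, connected or not, such that
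\[[\omega]\cdot(K_\omega+[D])\le0.\]
Then $(X,\omega,D)$ is a K\"ahler pair, and the complex surface $X$ is projective. If the inequality is strict, then $\lk(X\setminus D)=-\infty$.
\end{theorem}

The inequality only has to hold somewhere in the deformation class, as long as $\omega$ itself satisfies a weaker one.

\begin{theorem}\label{thm:general}
Let $D\subseteq(X,\omega)$ be a symplectic divisor with $[\omega]\cdot(2K_\omega+[D])<0$. If $(X,\omega,D)$ is deformation equivalent to a divisor as in Theorem \ref{thm:main}, then it is a K\"ahler pair.
\end{theorem}

We do not know whether the second hypothesis of Theorem \ref{thm:general} can be dropped. Example \ref{ex:half} shows that for every $c<\frac12$ there is a non-K\"ahler pair with $[\omega]\cdot(K_\omega+c[D])<0$.

\subsection{Exceptional spheres meeting the divisor twice}

The proof is an induction with two moves. One move blows down an exceptional sphere which meets $D$ at most twice. The other discards a spherical component of square at least $-1$. To undo the second move we need to know which curves survive on a very general deformation of a complex pair. This is done in Section \ref{section:generic}, and the same argument identifies the K\"ahler classes on that deformation. Adding curves along a generic path of almost complex structures is a familiar device, see \cite{MO,GS}.

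The difficult case is the one where $D$ looks like the exceptional divisor of a del Pezzo surface of Picard rank one. Here we must show that one of the moves is available. We take an exceptional curve $E$ of least degree and study adjoint classes such as $K+2E+D_1+D_2+D_3$. This method is due to D.-Q. Zhang \cite{ZhD} and Gurjar--Zhang \cite{GZ} in algebraic geometry. A symplectic form of it appears in \cite{LN1}.

The algebraic theory of these surfaces also uses the orbifold Bogomolov--Miyaoka--Yau inequality \cite{KM}, which is not available to us. Some such input is to be expected, since the classification changes in small characteristic \cite{La,PP}. We use instead that certain branched covers have $b_2^+=1$ (Lemma \ref{lem:cover}). This is a symplectic analogue of Nori's weak Lefschetz theorem \cite{No}. Branched covers were applied to related problems by Jo and Park \cite{JP1}.

\subsection{Comparison with open surfaces and orbifolds}

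Theorem \ref{thm:main} makes the theory of open algebraic surfaces available for the given symplectic form. The second sentence of the next corollary recovers the affine-ruledness theorem of \cite{LN1}. The first sentence extends it to all divisors, in the form that is valid in algebraic geometry.

\begin{corollary}\label{cor:ruled}
If $[\omega]\cdot(K_\omega+[D])<0$, then for a complex structure compatible with $\omega$ there are a smooth curve $\Sigma$ and a dominant morphism $\Sigma\times\CC\to X\setminus D$. If $D$ is connected or $X$ is irrational, this morphism can be chosen to be an open embedding.
\end{corollary}

\begin{corollary}\label{cor:orbifold}
Let $(Y,\omega)$ be a closed symplectic $4$-orbifold with isolated singular points and $c_1(Y)\cdot[\omega]>0$. Then $Y$ is homeomorphic to a projective surface $S$ with the same quotient singularities. If $b_2(Y)=1$, then $-K_S$ is ample. In that case $Y$ has at most four singular points, its smooth locus has finite fundamental group, and its local groups satisfy $\sum_p(1-1/|G_p|)\le3$.
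\end{corollary}

Jo and Park ask whether the last inequality holds for every symplectic rational homology projective plane. They prove it for rational double points \cite{JP1} and for vanishing canonical class \cite{JP2}. Corollary \ref{cor:orbifold} settles the case of negative canonical class.

\section{Symplectic divisors in dimension 4}

From now on $X$ is rational or ruled, so $b_2^+(X)=1$. We write $K=K_\omega$, identify homology with cohomology, and use one letter for a surface and its class. The \textbf{forward cone} is the component of $\{a^2>0\}$ containing $[\omega]$. An \textbf{exceptional class} is the class of an embedded symplectic sphere of square $-1$. Distinct exceptional classes pair non-negatively.

\subsection{Pairs and their deformations}\label{section:pairs}

It is convenient to relax orthogonality and to allow $D$ to be empty. A \textbf{pair} $(X,\omega,D)$ is a finite union $D=\sum D_i$ of closed connected embedded surfaces, with only transverse double points, whose components are holomorphic for some $\omega$-tame $J$. Such a $J$ is called \textbf{adapted}. A \textbf{deformation} is a smooth path of pairs on $X$. By isotopy extension we may keep $D$ fixed along it.

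Every symplectic divisor is a pair. Conversely, a small isotopy makes the crossings of a pair orthogonal \cite[Lemma 2.3]{Go}. This construction works with parameters, and it keeps orthogonal crossings orthogonal. After a small isotopy there is also an adapted $J$ which is integrable near $D$ \cite{MO}. The adapted structures form a convex set in the Cayley chart centered at any one of them. So a deformation lifts to a path of adapted structures with prescribed endpoints.

\begin{definition}\label{def:negative}
Let $\NN(X,D)$ be the set of classes in the closed forward cone which are non-negative on all $D_i$ and on all exceptional classes.
\begin{itemize}
\item The pair is \textbf{negative} if $a\cdot(K+D)<0$ for some $a\in\NN(X,D)$.
\item The pair is \textbf{realizable} if it can be deformed to a K\"ahler pair whose K\"ahler class $\alpha$ satisfies $\alpha\cdot(2K+D)<0$.
\end{itemize}
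\end{definition}

Both properties depend only on the deformation class, and both persist when a component is discarded. We often omit $\omega$ from the notation. Note that $a\cdot(K+D)<0$ implies $a\cdot(2K+D)<0$ for $a\in\NN(X,D)$. Sections \ref{section:ruled} and \ref{section:rational} prove that negative pairs are realizable.

\subsection{Taubes--Seiberg--Witten theory and \texorpdfstring{$J$}{J}-holomorphic curves}

Let $J$ be tame. A \textbf{curve} is an irreducible $J$-holomorphic subvariety, and a \textbf{$(-k)$-curve} is an embedded $J$-holomorphic sphere of square $-k$. A class is \textbf{effective} if it is a sum of curves, the empty sum included. A real class is \textbf{nef} if it is non-negative on all curves. When $X$ is irrational, $F$ denotes its fiber class.

\begin{theorem}[\cite{Ta,LL1,LL2}]\label{thm:SW}
Let $A$ be an integral class with $A^2-K\cdot A\ge0$. If $X$ is irrational, assume $A\cdot F\ne-1$. Then $A$ or $K-A$ is effective. Exceptional classes are effective, and so is a multiple of each integral class in the forward cone.
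\end{theorem}

In particular nef classes lie in the closed forward cone. We shall mostly use the following special case.

\begin{corollary}\label{cor:adjoint}
Let $R\neq0$ be effective with $R\cdot(K+R)\ge0$. If $X$ is irrational, assume $R\cdot F\ne1$. Then $K+R$ is effective.
\end{corollary}

The cone theorem of W. Zhang says that, when $b_2(X)\ge3$, the closed cone of curves is generated by its $K$-non-negative part and the $(-1)$-curves. It has the following consequence.

\begin{theorem}[{\cite[Theorem 1.1]{ZhW1}}]\label{thm:cone}
Suppose $b_2(X)\ge3$. If $a$ is nef and $a\cdot G\ge t\ge0$ for every $(-1)$-curve $G$, then $a+tK$ is nef.
\end{theorem}

By a \textbf{ruling} we mean a nef integral class $F$ with $F^2=0$ and $K\cdot F=-2$.

\begin{theorem}[\cite{LZ2,ZhW2}]\label{thm:fibers}
The fiber class of an irrational ruled manifold is a ruling for every tame $J$. For any ruling $F$, each point of $X$ lies on exactly one effective divisor in the class $F$. The support of each such divisor is a tree of embedded spheres.
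\end{theorem}

These divisors are the \textbf{fibers}. A curve $C$ is \textbf{vertical} if $F\cdot C=0$, and then it lies in a fiber. Otherwise it is \textbf{horizontal}, and it is a \textbf{section} if $F\cdot C=1$. In a reducible fiber, a $(-k)$-curve of multiplicity $\mu$ has neighbors of total multiplicity $k\mu$. Together with $K\cdot F=-2$, this shows that a fiber made of $(-1)$- and $(-2)$-curves has one of three types.
\begin{itemize}
\item[(A)] A reduced chain with $(-1)$-curves at its two ends and a possibly empty chain of $(-2)$-curves between them.
\item[(B)] $2G+C+C'$, where the $(-1)$-curve $G$ meets the $(-2)$-curves $C$ and $C'$.
\item[(C)] The only $(-1)$-curve has multiplicity two, and it meets just one other component.
\end{itemize}

\begin{lemma}\label{lem:generic}
The following hold for a generic adapted $J$, and for all interior members of a generic path of adapted structures with given endpoints.
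\begin{enumerate}
\item Every curve $C\not\subseteq D$ with $C^2<0$ is a $(-1)$-curve, and it meets $D$ transversely at smooth points of $D$.
\item The nef cone is $\NN(X,D)$.
\item An exceptional class which is non-negative on all $D_i$ is the class of a $(-1)$-curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Curves not contained in $D$ are made regular by perturbing $J$ away from $D$. Their indices are even, so even in a generic path a curve of geometric genus $g$ has $-K\cdot C+g-1\ge0$. Adjunction gives $C^2\ge g-1$, and $C^2<0$ forces $C$ to be a $(-1)$-curve. Being tangent to $D$, or passing through a crossing, is a condition of real codimension two \cite[Section 6]{CM}. This proves (1). Part (2) follows from (1), Theorem \ref{thm:SW} and the light cone lemma.

For (3), the exceptional class $G$ is effective, so it has a component $C$ with $G\cdot C<0$. Then $C^2<0$ and $C\not\subseteq D$. So $C$ is an exceptional class, and $C=G$.
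\end{proof}

\begin{lemma}\label{lem:forest}
Let $(X,D)$ be negative. If $X$ is rational, then $D$ is a disjoint union of trees of spheres. If $X$ is irrational, then $F\cdot D\le1$.
\end{lemma}

\begin{proof}
Suppose not. In the rational case let $R\subseteq D$ be a component of positive genus or a cycle. In the irrational case let $R$ be the sum of the horizontal components, all of which have positive genus. By Corollary \ref{cor:adjoint}, $K+R$ is effective for generic $J$. But a nef class is negative on $K+D$, and hence on $K+R$.
\end{proof}

\subsection{Operations on symplectic divisors}

Let $(X,D+G)$ be a pair in which $G$ is an exceptional sphere. Suppose that $G$ meets $D$ in at most two points, and that these lie on different components. Blowing down $G$ gives a pair $(X',D')$. We identify $H^2(X')$ with $G^\perp$.

\begin{lemma}\label{lem:blowup}
\begin{enumerate}
\item $(X,D+G)$ is realizable if and only if $(X',D')$ is.
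\item $\NN(X',D')\subseteq\NN(X,D+G)$.
\item If $a\in\NN(X,D)$, then $a'=a+(a\cdot G)G$ lies in $\NN(X',D')$. For every $k$,
\begin{equation}\label{eq:blowdown}
a'\cdot(kK'+D')=a\cdot(kK+D)+(a\cdot G)(G\cdot D-k).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Symplectic blowup and blowdown of pairs can be performed in families. The deformation class of a blowup does not depend on the ball, only on the stratum of $D'$ containing its center. Small blowups of K\"ahler pairs are K\"ahler. For these facts see \cite[Section 7.1]{MS}, \cite[Section 2]{LM1} and \cite[Section 6]{LN1}. They give the ``if'' part of (1).

Conversely, suppose $(X,D+G)$ is K\"ahler with class $\alpha$, and contract $G$ holomorphically. The class $\alpha'=\alpha+(\alpha\cdot G)G$ is K\"ahler on $X'$, and
\[\alpha'\cdot(2K'+D')=\alpha\cdot(2K+D+G)+(\alpha\cdot G)(G\cdot D-3)<0.\]
Linear interpolation joins the given K\"ahler form on $X$ to a small blowup of a K\"ahler form on $X'$. This proves (1).

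By the blowup formula \cite{LL2}, an exceptional class of $X$ projects to an effective class of $X'$. With Lemma \ref{lem:generic}(2), this gives (2). Part (3) is a direct computation.
\end{proof}

\section{Generic complex structures on a pair}\label{section:generic}

The following vanishing explains the role of $2K+D$. For earlier results of this kind, see \cite{FZ,KM}.

\begin{lemma}\label{lem:vanishing}
Let $D$ be a simple normal crossing divisor on a smooth projective surface $X$. If $\beta\cdot(2K+D)<0$ for a nef class $\beta$, then $H^2(X,T_X(-\log D))=0$.
\end{lemma}

\begin{proof}
Otherwise Serre duality gives a non-zero map $\eta\colon T_X(-\log D)\to K_X$. Its kernel is a line bundle $L$ with $\beta\cdot L\ge-\beta\cdot(2K+D)>0$. So $L$ has positive degree with respect to an ample class near $\beta$. By Miyaoka's theorem (\cite{My}, \cite[Chapter 7]{Bru}), the general leaf of the foliation $L\subseteq T_X$ is a rational curve. Hence the foliation becomes a $\PP^1$-fibration on a blowup $\tilde X$.

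Let $\tilde D$ be the reduced preimage of $D$. Logarithmic $1$-forms and holomorphic $2$-forms pull back. So $\eta$ defines a non-zero section of $\Omega^1_{\tilde X}(\log\tilde D)\otimes K_{\tilde X}$ which annihilates the fibers. On a general fiber this is a non-zero section of the conormal bundle twisted by $K_{\tilde X}$. That bundle is $\mathcal O(-2)$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:generic}
Let $(X,D)$ be realizable. Let $a$ be a class in the forward cone which is positive on all $D_i$ and on all exceptional classes, and suppose $a\cdot(2K+D)<0$. Then $(X,D)$ can be deformed to a K\"ahler pair with K\"ahler class $a$ and the following property.
\begin{itemize}
\item[$(*)$] Let $C\not\subseteq D$ be a curve with $C^2<0$, and suppose $\beta\cdot(2K+D+C)<0$ for some nef class $\beta$. Then $C$ is a $(-1)$-curve, and it meets $D$ transversely at smooth points of $D$.
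\end{itemize}
\end{proposition}

\begin{proof}
Start from a K\"ahler pair with class $\alpha$ as in Definition \ref{def:negative}. It is projective because $h^{2,0}=0$. By Lemma \ref{lem:vanishing} and \cite{Ka}, it has a versal family $(X_s,D_s)$ over a ball $B$. After shrinking $B$, the family is projective, $\alpha$ is K\"ahler on every $X_s$, and every Kodaira--Spencer map $T_sB\to H^1(T_{X_s}(-\log D_s))$ is onto.

Consider triples $(s,\pi,\tilde D)$ of the following kind. Here $\pi\colon\tilde X\to X_s$ is a composite of point blowups, and $\tilde D$ is a simple normal crossing divisor containing $\pi^{-1}(D_s)$ and the exceptional curves. Stratify the relative Hilbert schemes of the universal iterated blowups. Then these triples are parametrized by countably many complex manifolds over $B$, each carrying a family of normal crossing pairs. By Sard's theorem we may choose $s$ to be a regular value for all of them.

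Write $(X,D)$ for $(X_s,D_s)$. For every triple over $s$, the inclusion
\[\mathcal A=T_{\tilde X}(-\log\tilde D)\longrightarrow\mathcal B=\pi^*T_X(-\log D)\]
is then surjective on $H^1$, because $H^1(\mathcal B)=H^1(T_X(-\log D))$.

We prove $(*)$. Let $\pi$ be a log resolution of $D+C$, and let $\tilde D$ be the reduced preimage of $D+C$. Lemma \ref{lem:vanishing}, applied to $\pi^*\beta$, gives $H^2(\mathcal A)=0$. Therefore $H^1(\mathcal B/\mathcal A)=0$. The sheaf $\mathcal B/\mathcal A$ has one-dimensional support, so $H^1$ of each of its quotients vanishes.

Let $u\colon\tilde C\to X$ be the normalization of $C$. Let $g$ be its genus and $n$ the number of points of $u^{-1}(D)$. One quotient of $\mathcal B/\mathcal A$ is the line bundle
\[N=\big(u^*T_X(-\log D)\big/T_{\tilde C}(-\log u^{-1}(D))\big)\big/\text{torsion}.\]
Since $H^1(N)=0$,
\[g-1\le\deg N\le-(K+D)\cdot C+2g-2+n.\]
As $n\le D\cdot C$, this gives $-K\cdot C\ge1-g$. Adjunction then gives $C^2\ge g-1$. Since $C^2<0$, we have $g=0$, and equality holds throughout. Thus $C$ is a $(-1)$-curve and $n=D\cdot C$, which proves $(*)$.

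Suppose that $a$ is not K\"ahler on $X$. Let $\beta$ be the first non-K\"ahler class on the segment from $\alpha$ to $a$. It is nef, $\beta^2>0$, and $\beta\cdot(2K+D)<0$. It is also positive on all $D_i$ and on all exceptional classes. By the Nakai--Moishezon criterion for real classes \cite{CP}, there is a curve $C$ with $\beta\cdot C=0$. Then $C^2<0$ and $C\not\subseteq D$. By $(*)$ the class $C$ is exceptional, a contradiction.
\end{proof}

\begin{lemma}\label{lem:add}
Let $(X,D+C)$ be a pair in which $C$ is a sphere with $C^2\ge-1$. Suppose that $(X,D)$ is realizable, and that $a\cdot(2K+D+C)<0$ for some $a\in\NN(X,D+C)$. Then $(X,D+C)$ is realizable.
\end{lemma}

\begin{proof}
First let $C^2=-1$. After adding a small multiple of $[\omega]$ to $a$, Proposition \ref{prop:generic} applies to $(X,D)$. Let $J_1$ be the resulting complex structure. The class $C$ is effective for $J_1$, so it has a component $C_1$ with $C\cdot C_1<0$. Then $C_1^2<0$, $C_1\not\subseteq D$ and $a\cdot C_1\le a\cdot C$. By $(*)$, $C_1$ is a $(-1)$-curve transverse to $D$. Its class must be $C$.

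Let $J_0$ be adapted to $D+C$. Join $J_0$ to $J_1$ by a generic path adapted to $D$, lying over the given deformation. By Lemma \ref{lem:generic}, each $J_t$ has a unique $(-1)$-curve $C_t$ in the class $C$, and $C_t$ is transverse to $D$. By automatic transversality these curves form a smooth family. So $D+C_t$ is the required deformation.

Now let $C^2=k\ge0$. Blow up $k+1$ points of $C\setminus D$, with exceptional spheres $E_j$. By Lemma \ref{lem:blowup}(1), the pair $(\tilde X,D+\sum E_j)$ is realizable. By Lemma \ref{lem:blowup}(2), the first case allows us to add the proper transform of $C$. Then we blow down the $E_j$, using Lemma \ref{lem:blowup}(1) again.
\end{proof}

\section{Irrational ruled manifolds}\label{section:ruled}

We begin with the minimal case, in a form that also covers genus zero.

\begin{lemma}\label{lem:base}
Suppose $X$ is an $S^2$-bundle whose fibers are holomorphic for an adapted $J$. If $D$ consists of at most two disjoint sections, then $(X,D)$ is realizable.
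\end{lemma}

\begin{proof}
The group of orientation-preserving diffeomorphisms of $S^2$ retracts to $SO(3)$. The subgroups fixing one or two points retract to $SO(2)$. So we can identify the bundle $p\colon X\to\Sigma$ with $\PP(L\oplus\mathcal O)$, in such a way that $D$ consists of coordinate sections.

Let $\omega_1$ be a K\"ahler form and $\sigma$ an area form on $\Sigma$. The forms $\omega+s\,p^*\sigma$ and $\omega_1+s\,p^*\sigma$ are symplectic and positive on $D$ for all $s\ge0$. By Thurston's argument, so is the segment between them when $s$ is large. For large $s$ the class $[\omega_1]+sF$ is negative on $2K+D$.
\end{proof}

The next result is essentially \cite[Theorem 1.8]{LN1}. We include a proof, since it is a simple model for the rational case.

\begin{theorem}\label{thm:irrational}
Every negative pair on an irrational ruled manifold is realizable.
\end{theorem}

\begin{proof}
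We use induction on $b_2(X)$, and then on the number of components. By Lemma \ref{lem:forest}, $D$ consists of vertical spheres and at most one section. By Lemma \ref{lem:add} and induction, we may assume that all the spheres have square at most $-2$. If $b_2(X)=2$, Lemma \ref{lem:base} applies.

Otherwise take a generic $J$ and a $(-1)$-curve $G$ in a reducible fiber. We claim that $G$ meets $D$ in at most two points, on different components. If $G$ meets the section, then $G$ has multiplicity one, so it has only one neighbor in its fiber. If $G$ met three vertical curves $C_i$, then $K+2G+C_1+C_2+C_3$ would be effective by Corollary \ref{cor:adjoint}. But $F$ is nef and is negative on this class. Since fibers are trees, the claim follows.

The blowdown satisfies $F\cdot(K'+D')<0$, so it is negative. Induction and Lemma \ref{lem:blowup} complete the proof.
\end{proof}

\section{Rational manifolds}\label{section:rational}

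Throughout this section $X$ is rational. The whole difficulty lies in finding a curve to blow down.

\begin{definition}
A $(-1)$-curve $G$ is \textbf{good} if $G\cdot D\le1$, or if $G$ meets $D$ in exactly two points, lying on two different components at least one of which is a $(-2)$-curve.
\end{definition}

\begin{proposition}\label{prop:key}
Let $(X,D)$ be negative, with $b_2(X)\ge3$ and $D_i^2\le-2$ for all $i$. Let $J$ be generic. Then there is a $(-1)$-curve $G$ such that either $G$ is good, or $a\cdot(K+D+2G)<0$ for some $a\in\NN(X,D)$.
\end{proposition}

In Sections \ref{section:rankone}--\ref{section:cusp} we assume that there is no such curve, and we derive a contradiction. Section \ref{section:rankone} shows that $D$ then has the shape of the exceptional divisor of a rank one del Pezzo surface. Section \ref{section:cover} provides the topological input. Sections \ref{section:minimal} and \ref{section:cusp} analyze an exceptional curve of least degree. The induction is completed in Section \ref{section:induction}.

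\subsection{Reduction to rank one}\label{section:rankone}

We write $b_C=-C^2$ for a component $C$ of $D$, and $b_i$ for $b_{D_i}$. We use the following standard fact. If a divisor $\Xi$ is supported on a negative definite configuration and is non-positive on each of its components, then $\Xi\ge0$.

\begin{lemma}\label{lem:rankone}
The components of $D$ form a basis of a negative definite subspace of codimension one. Define $\Delta=\sum d_iD_i$ by $(K+\Delta)\cdot D_i=0$ for all $i$. Then $h=-K-\Delta$ is nef, $h^2>0$, and $h\cdot G>0$ for every $(-1)$-curve $G$.
\end{lemma}

\begin{proof}
Choose $a$ spanning an extremal ray of $\NN(X,D)$ with $a\cdot(K+D)<0$. By our assumption, $a\cdot G\ge-\frac12a\cdot(K+D)>0$ for all $(-1)$-curves $G$. By Theorem \ref{thm:cone}, $(a+tK)^2\ge0$ for small $t>0$. Since $a\cdot K<0$, it follows that $a^2>0$.

Only finitely many hyperplanes $G^\perp$ meet a small neighborhood of $a$, and none of them contains $a$. So near $a$ the nef cone is cut out by those $D_i$ which are orthogonal to $a$. By extremality they span $a^\perp$. They are linearly independent, because they are distinct curves spanning a negative definite space.

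Suppose $a\cdot D_j>0$ for some $j$. The projection of $D_j$ to $\RR a$ is then a positive multiple of $a$, and it is a non-negative combination of components of $D$. This gives $a\cdot K\ge0$, a contradiction. Hence $D$ spans $a^\perp$. Finally $h\in\RR a$ and $a\cdot h=-a\cdot K>0$.
\end{proof}

We have $\Delta\ge0$. Put
\[\deg A=h\cdot A,\qquad v=h^2=-\deg K>0.\]
Let $e>0$ be the least degree of a $(-1)$-curve. A $(-1)$-curve of degree $e$ is called \textbf{minimal}. For every $(-1)$-curve $G$,
\begin{equation}\label{eq:degree}
\Delta\cdot G=1-\deg G\le1-e<1.
\end{equation}
A curve $C\not\subseteq D$ has positive degree, so $-K\cdot C=\deg C+\Delta\cdot C>0$. By Theorem \ref{thm:cone}, $\deg C\ge e$.

Consider a reducible fiber of a ruling $F$, with multiplicities $\mu$. From $K\cdot F=-2$ we get
\begin{equation}\label{eq:fiber}
2+\sum_{C\subseteq D}\mu_C(b_C-2)=\sum_{G^2=-1}\mu_G\le\frac{\deg F}{e}.
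\end{equation}
Equality holds on the right only if all $(-1)$-curves in the fiber are minimal.

We write $d_C$ for the coefficient of $C$ in $\Delta$. The coefficients can only grow when the configuration is enlarged or when the $b_C$ increase. So they are bounded below by the following values, where $[b_1,\dots,b_k]$ denotes a chain.
\begin{equation}\label{eq:table}
\begin{gathered}
{[b]}:\ 1-\tfrac2b,\qquad
[3,2^{(j)}]:\ \big(\tfrac{j+1}{2j+3},\tfrac{j}{2j+3},\dots,\tfrac1{2j+3}\big),\\
[3,3]:\ \big(\tfrac12,\tfrac12\big),\qquad
[4,2]:\ \big(\tfrac47,\tfrac27\big),\qquad
[4,2,2]:\ \big(\tfrac35,\tfrac25,\tfrac15\big),\\
[5,2]:\ \big(\tfrac23,\tfrac13\big),\qquad
[2,4,2]:\ \big(\tfrac13,\tfrac23,\tfrac13\big).
\end{gathered}
\end{equation}
In addition, consider a chain $[3,2^{(j)}]$ with $j\ge0$ and two further $(-2)$-curves attached to its last member. It has coefficient $\frac12$ along the whole chain.

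\begin{lemma}\label{lem:tools}
Let $A$ be an integral class with $A\cdot D_i\ge0$ for all $i$.
\begin{enumerate}
\item If $A$ is effective and $\deg A<e$, then $A=0$.
\item If $A$ is effective, $\deg A<2e$, and $A\cdot G<0$ for a $(-1)$-curve $G$, then $A=G$. Such a $G$ exists whenever $A$ is effective and $A^2<0$.
\item If $A^2=K\cdot A=-1$ and $A\cdot F=0$ for a ruling $F$, then $A$ is a $(-1)$-curve.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $A$ is supported on $D$, so $A^2\ge0$ and $A=0$.

In (2), $Z=A-G$ is effective of degree less than $e$, so it is supported on $D$. From $A\cdot G<0$ we get $Z\cdot G=0$. Then $Z^2=A\cdot Z\ge0$, so $Z=0$. The last assertion of (2) follows from Lemma \ref{lem:generic}(1).

In (3), $F\cdot(K-A)<0$, so $A$ is effective by Theorem \ref{thm:SW}. Hence $A\cdot G=-m<0$ for a vertical $(-1)$-curve $G$. The class $A-mG\in F^\perp$ has square $m^2-1$. So $m=1$ and $A-G\in\RR F$. Since $K\cdot(A-G)=0$, we have $A=G$.
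\end{proof}

\begin{lemma}\label{lem:twice}
A $(-1)$-curve $G$ with $G\cdot D\le2$ meets a single component of $D$ twice.
\end{lemma}

\begin{proof}
Otherwise, since $G$ is not good, $G\cdot D_j\le b_j-2$ for all $j$. Let $G+\Xi$ be the projection of $G$ to $\RR h$, with $\Xi$ supported on $D$. Then $(\Delta-\Xi)\cdot D_j\le0$ for all $j$, so $\Xi\le\Delta$. This gives
\[0<(G+\Xi)^2=-1+G\cdot\Xi\le-1+G\cdot\Delta<0,\]
which is absurd.
\end{proof}

\subsection{Branched covers}\label{section:cover}

\begin{lemma}\label{lem:cover}
Let $W$ and $R$ be disjoint unions of embedded $J$-holomorphic curves in $X$, each having only transverse double points. Suppose that $R$ is connected and supports an effective nef $\QQ$-divisor $P$ with $P^2>0$ and $K\cdot P<0$.
\begin{enumerate}
\item No connected finite cover of $X\setminus W$ contains two disjoint $2$-cycles of positive square. In particular, the preimage of $R$ in such a cover is connected.
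\item Suppose the components of $W$ are linearly independent. Let $L\subseteq H_2(X;\ZZ)$ be their span and $\bar L$ its primitive closure. Then $\bar L/L$ is isomorphic to a quotient of $H_1(R;\ZZ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a small isotopy of $W$ and a change of $J$ near $W$, we may assume that $J$ is integrable near $W$. The cover extends over $W$ as a finite map from a normal complex space. This space has cyclic quotient singularities over the crossings. Resolving them gives a closed almost complex manifold $\hat X$ and a holomorphic map $\pi\colon\hat X\to X$, which is projective over a neighborhood of $W$.

Choose a $\pi$-ample divisor supported on the exceptional curves. Patch local Fubini--Study metrics on its line bundle, using a partition of unity on $X$, and use the flat metric away from $W$. The curvature is a closed form $\sigma$ which is positive on the complex lines in $\ker d\pi$. So $\pi^*\omega+\delta\sigma$ tames the almost complex structure of $\hat X$ for small $\delta>0$.

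The preimage of $P$ is nef and has negative canonical degree. Hence $K_{\hat X}$ is not effective, and $b_2^+(\hat X)=1$ by Taubes' theorem \cite{Ta}. This proves (1).

For (2), note that $X$ is simply connected. So $H_1(X\setminus W;\ZZ)$ is the cokernel of $H_2(X;\ZZ)\to\operatorname{Hom}(L,\ZZ)$, which is isomorphic to $\bar L/L$. By (1), $H_1(R;\ZZ)$ surjects onto this finite group.
\end{proof}

We also use two classical facts about rational surfaces \cite[Chapter 8]{Do}. If $K^2=9-n$ with $6\le n\le8$, then $K^\perp$ is the root lattice $\mathsf E_n$, and its Weyl group preserves the exceptional classes. If $b_2\le10$, every integral class with $G^2=K\cdot G=-1$ is exceptional.

\subsection{Exceptional curves of minimal degree}\label{section:minimal}

\begin{lemma}\label{lem:noloop}
A minimal curve $E$ meets each connected component of $D$ at most once. Consequently $E\cdot D\ge3$.
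\end{lemma}

\begin{proof}
Suppose not. Then $E+D$ contains a cycle $R$ through $E$. The class $K+R$ is effective, is non-negative on all $D_i$, and has degree $e-v$. So $K+R=0$ by Lemma \ref{lem:tools}(1). It follows that the components of $D$ outside $R$ are $(-2)$-curves disjoint from $R$, and that $E\cdot D=2$. By Lemma \ref{lem:twice}, $R=E+D_1$ with $E\cdot D_1=2$. By \eqref{eq:degree}, $b_1\le3$.

Now $K^2=3-b_1$, so $b_2(X)\le10$ and $W=D-D_1$ has $5+b_1$ components. The blowdown of $E$ has canonical class $-(2E+D_1)$, of square $4-b_1$. So $W$ spans a sublattice $L$ of finite index in $\Lambda=\{E,D_1\}^\perp\cong\mathsf E_{5+b_1}$. By Lemma \ref{lem:cover} with $P=2E+D_1$, the group $\Lambda/L$ is cyclic, and hence so is $L^*/\Lambda^*$. Therefore $L^*/L$ is generated by three elements if $b_1=2$. If $b_1=3$, it is generated by two elements and its order is a square.

Let $\theta$ be the highest root of a connected component of $W$. Each class $G$ below satisfies $G^2=K\cdot G=-1$ and is non-negative on all $D_i$. So it is a $(-1)$-curve by Lemma \ref{lem:generic}(3).

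Let $b_1=2$. Then $G=E+D_1-\theta$ is good unless the component is $\mathsf A_1$. So $L=7\mathsf A_1$, whose discriminant group needs seven generators. This is a contradiction.

Let $b_1=3$. If the component has type $\mathsf D$ or $\mathsf E$, then $G=2E+D_1-\theta$ is good. Suppose it is a chain $C_1+\dots+C_k$ with $k\ge4$. Then
\[G=3E+2D_1-\theta-(C_2+\dots+C_{k-1})\]
meets only $C_2$ and $C_{k-1}$, so it is good. Hence $L$ is a sum of copies of $\mathsf A_1$, $\mathsf A_2$ and $\mathsf A_3$. At most two summands have even determinant, and at most two are $\mathsf A_2$. In rank eight this leaves $2\mathsf A_3+\mathsf A_2$ and $\mathsf A_3+2\mathsf A_2+\mathsf A_1$. Their determinants are $48$ and $72$, which are not squares.

The last assertion now follows from Lemma \ref{lem:twice}.
\end{proof}

\begin{lemma}\label{lem:type}
A minimal curve $E$ meets exactly three components $D_1,D_2,D_3$ of $D$, and $(b_1,b_2,b_3)=(2,3,b)$ with $3\le b\le5$. The class
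\[\Gamma=K+2E+D_1+D_2+D_3\]
is either zero or a $(-1)$-curve of degree $2e-v$ disjoint from $E+D_1+D_2+D_3$.
\end{lemma}

\begin{proof}
Let $E$ meet $D_1,\dots,D_s$, and define $\Gamma$ using any three of these curves. By \eqref{eq:degree} and \eqref{eq:table}, $\sum_{i\le3}1/b_i>1$. So
\begin{equation}\label{eq:P}
P=E+\sum_{i\le3}D_i/b_i\quad\text{is nef, with }P^2>0\text{ and }K\cdot P<0.
\end{equation}
The class $\Gamma$ is orthogonal to $E,D_1,D_2,D_3$, and it is effective by Corollary \ref{cor:adjoint}. It is non-negative on all components of $D$ and has degree $2e-v$. If $\Gamma\ne0$, then $\Gamma^2<0$ by the Hodge index theorem, and Lemma \ref{lem:tools}(2) shows that $\Gamma$ is a $(-1)$-curve.

Suppose $b_1=b_2=2$. Then $F=2E+D_1+D_2$ is a ruling of degree $2e$. By \eqref{eq:fiber}, its reducible fibers have type (A), (B) or (C), and all their $(-1)$-curves are minimal. If $\Gamma\neq0$, then $\Gamma$ is vertical and hence minimal.

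If $s\ge4$, then $\Gamma\cdot D_4=b_4$, so \eqref{eq:degree} forces $b_4=2$. By symmetry $b_i=2$ for all $i\le s$. Then $\Gamma$ is a minimal curve meeting $D_4$ twice, contrary to Lemma \ref{lem:noloop}. So $s=3$. Since $\sum1/b_i>1$, it remains to exclude $b_1=b_2=2$. In that case the horizontal components of $D$ are $D_3$ and the curves adjacent to $D_1$ or $D_2$, and the latter are sections.

Suppose $\Gamma\neq0$. Then $\Gamma=K+F+D_3$. So every vertical $(-2)$-curve meeting $\Gamma$ also meets $D_3$. Moreover $D_3\cdot G=1+\Gamma\cdot G$ for every vertical $(-1)$-curve $G$. Consider the fiber containing $\Gamma$.
\begin{itemize}
\item In type (A), the other $(-1)$-curve meets the connected component of $D_3$ twice.
\item In type (B), $\Gamma$ itself meets that connected component twice.
\item In type (C), $\Gamma$ meets neither $D_3$ nor a section, so $\Gamma\cdot D=1$.
\end{itemize}
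Each case contradicts Lemma \ref{lem:noloop}.

Suppose $\Gamma=0$. Then the remaining components of $D$ are $(-2)$-curves disjoint from $E+D_1+D_2+D_3$. Since $K^2=4-b_3$, there are $b_3+2\ge4$ of them. Every vertical $(-1)$-curve meets $D_3$ once, and $D_3$ is the only horizontal component. So a fiber of type (A) or (C) would contain a good curve.

Hence, besides the fiber of $E$, there are two fibers $2G+C_1+C_2$ and $2G'+C_3+C_4$ of type (B). Then $C_1+C_2+C_3+C_4=2(F-G-G')$. This contradicts Lemma \ref{lem:cover}(2), applied with $W=\sum C_i$ and the divisor $P$ of \eqref{eq:P}.
\end{proof}

\subsection{Minimal curves of type \texorpdfstring{$(2,3,b)$}{(2,3,b)}}\label{section:cusp}

Fix $E,D_1,D_2,D_3,b$ and $\Gamma$ as in Lemma \ref{lem:type}. Then
\begin{equation}\label{eq:sum}
d_1+d_2+d_3=1-e<1.
\end{equation}
The classes
\[\eps_1=2E+D_1+D_2,\qquad\eps_2=E+D_1,\qquad\eps_3=E\]
are pairwise orthogonal exceptional classes, and they are orthogonal to $\Gamma$. Let $H$ be the lattice orthogonal to them and to $\Gamma$. It is the homology of a blowdown whose canonical class is
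\[K_0=K-\eps_1-\eps_2-\eps_3-\Gamma=-(6E+3D_1+2D_2+D_3),\qquad K_0^2=6-b.\]
So $\Lambda=H\cap K_0^\perp$ is the root lattice $\mathsf E_{b+3}$. Moreover $D$ has $b+6$ components if $\Gamma=0$, and $b+7$ components otherwise.

Call a component of $D$ a \textbf{neighbor} if it is adjacent to $D_1$, $D_2$ or $D_3$. A neighbor is adjacent to only one of them, and it is disjoint from $E$. Let $D^\circ$ consist of the components disjoint from $E+D_1+D_2+D_3$. By the definition of $\Gamma$,
\begin{equation}\label{eq:Gamma}
\Gamma\cdot C=b_C-1\ \text{ for a neighbor }C,\qquad\Gamma\cdot C=b_C-2\ \text{ for }C\subseteq D^\circ.
\end{equation}
For $C\subseteq D^\circ$ put $\bar C=C+(b_C-2)\Gamma\in\Lambda$.

\begin{lemma}\label{lem:roots}
The components of $D^\circ$ are $(-2)$- or $(-3)$-curves, and the classes $\bar C$ are linearly independent roots. Suppose there are $b+3$ of them. Then $H$ has a standard basis, consisting of a line class $\ell$ and exceptional classes $x_1,\dots,x_{b+3}$, in which the $\bar C$ are the simple roots $\ell-x_1-x_2-x_3$ and $x_i-x_{i+1}$.
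\end{lemma}

\begin{proof}
If $\Gamma\ne0$, then $\Gamma$ and the components of $D$ are independent, because $\deg\Gamma>0$. So the $\bar C$ are independent. As $\Lambda$ is negative definite, $\bar C^2=-b_C+(b_C-2)^2<0$. Hence $b_C\le3$ and $\bar C^2=-2$. Distinct $\bar C$ pair non-negatively.

Apply Lemma \ref{lem:cover}(2) with $W=D^\circ+\Gamma$ and the divisor $P$ of \eqref{eq:P}. It shows that the $\bar C$ span a primitive sublattice. If there are $b+3$ of them, they span $\Lambda$ and so form a simple system. The Weyl group acts transitively on simple systems.
\end{proof}

Let $\nu$ be the number of neighbors, and let $\tau$ be the number of $(-3)$-curves in $D^\circ$. We denote the latter curves by $T,T',\dots$

\begin{lemma}\label{lem:count}
We have $\Gamma\ne0$, $\nu\ge2$ and $\tau\ge1$. Every neighbor is a $(-2)$-curve and is disjoint from the curves $T$. Moreover,
\begin{equation}\label{eq:noether}
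\sum_Td_T=v-d_2+(b-2)(1-d_3)>(b-3)(1-d_3).
\end{equation}
\end{lemma}

\begin{proof}
If $\Gamma=0$, then $\nu=\tau=0$ by \eqref{eq:Gamma}, and $D^\circ$ has $b+3$ components. The class $x_{b+3}$ of Lemma \ref{lem:roots} meets only $D_3$ and one $(-2)$-curve, once each. By Lemma \ref{lem:generic}(3) it is a good curve. So $\Gamma\ne0$. Then $D^\circ$ has $b+4-\nu$ components, so $\nu\ge1$.

Suppose a neighbor $M$ has $b_M\ge3$. By \eqref{eq:Gamma} and \eqref{eq:degree}, $(b_M-1)d_M<1$. By \eqref{eq:table}, $b_M=3$ and $M$ is adjacent to $D_1$. The class $K+\Gamma+M$ is effective and non-negative on all components of $D$. It has degree $2e-2v$ and pairs to $-1$ with $E$. So $K+\Gamma+M=E$ by Lemma \ref{lem:tools}(2).

Intersecting this identity with $D_3$ gives $b=3$. Intersecting it with the other components gives $\nu=1$ and $\tau=0$. So Lemma \ref{lem:roots} provides a basis $\ell,x_1,\dots,x_6$. Consider the exceptional class
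\[G=3\ell-x_1-x_2-x_3-2\eps_1-\eps_2-\eps_3-\Gamma.\]
It is orthogonal to each of
\[D_1=\eps_2-\eps_3,\qquad D_2=\eps_1-\eps_2-\eps_3,\qquad D_3=-K_0-2\eps_1-\eps_2-\eps_3.\]
It meets $M=E-K-\Gamma$ once. It meets the root $x_3-x_4$ once and is orthogonal to the other simple roots. So $G$ is a good curve, a contradiction.

Thus all neighbors are $(-2)$-curves. By \eqref{eq:Gamma}, $\Gamma$ meets each neighbor and each $T$ once, and it meets no other component. By Lemma \ref{lem:twice}, $\nu+\tau\ge3$.

Suppose that $\nu=1$, and let $N$ be the neighbor. Then the $\bar C$ form a simple system of $\Lambda$, and there are two curves $T,T'$. Since $\bar T\cdot\bar T'>0$, these are adjacent simple roots. We have $N\cdot\bar C\ge0$ for all $C$, and $N\cdot\bar T,\,N\cdot\bar T'\ge1$. So for the highest root $\theta$, the number $N\cdot\theta$ is at least the sum of two adjacent coefficients of $\theta$. This sum is at least $3,3,5$ for $b=3,4,5$ respectively.

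On the other hand, put $k=-K_0\cdot N\in\{1,2,3\}$. The projection of $N$ to $H$ has square $k-2$. The Cauchy--Schwarz inequality in $\Lambda$ gives
\[(N\cdot\theta)^2\le2\Big(\frac{k^2}{6-b}-k+2\Big).\]
The right side is at most $4,7,16$ for $b=3,4,5$ respectively. This is a contradiction, so $\nu\ge2$.

Since $K^2=2-b$, the identity $v=K^2+K\cdot\Delta$ gives the equality in \eqref{eq:noether}. The inequality follows from \eqref{eq:sum}. In particular $\tau\ge1$.

Finally, suppose a neighbor $N$ meets some $T$. Lemma \ref{lem:tools}(2) gives $K+\Gamma+N+T=E$, exactly as above. But a third component meeting $\Gamma$ pairs positively with the left side and trivially with $E$.
\end{proof}

Fix one curve $T$. For two neighbors $N,N'$ put
\begin{equation}\label{eq:FQ}
F=2\Gamma+N+N',\qquad Q=K+F+T.
\end{equation}
Then $F$ is a ruling of degree $4e-2v$, and $E$ is vertical. The class $Q$ lies in the lattice $\Lambda'=\{\Gamma,N,N',T\}^\perp$, which is negative definite because $F\cdot T=2$. Also $Q^2=K\cdot Q=1-b$, and $Q\cdot A=K\cdot A$ for all $A\in\Lambda'$.

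\begin{lemma}\label{lem:neighbors}
Two neighbors $N,N'$ are adjacent to different curves $D_i,D_j$, and the third curve $D_k$ has $b_k\le3$.
\end{lemma}

\begin{proof}
The fiber of $E$ contains each of $D_1,D_2,D_3$ that is adjacent to neither $N$ nor $N'$. Since $\deg F<4e$, \eqref{eq:fiber} shows that the sum of $b_i-2$ over these curves is at most $1$. This proves the second claim. It also shows that $N$ and $N'$ are not both adjacent to $D_1$.

If both are adjacent to $D_2$, then $b=3$, and we may exchange $D_2$ with $D_3$. So suppose both are adjacent to $D_3$. Then all $\eps_i$ lie in $\Lambda'$, and $Q\cdot\eps_i=-1$. Hence $Q^2\le-3$, that is, $b\ge4$. Now \eqref{eq:table} gives $d_3\ge\frac23$ and $d_2\ge\frac13$, contrary to \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Write $N_i$ for the neighbor adjacent to $D_i$, when it exists. If $N_1$ exists, then $d_{N_1}=2d_1$, and otherwise $d_1=0$. By Lemma \ref{lem:neighbors}, after exchanging $D_2$ and $D_3$ if necessary, we may assume that $N_3$ exists. By \eqref{eq:table} and \eqref{eq:sum}, $b\le4$. The inequality $\Delta\cdot\Gamma\le\Delta\cdot E$ implies
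\begin{equation}\label{eq:upper}
\sum_Td_T\le d_2+d_3-d_{N_2}-d_{N_3},
\end{equation}
where $d_{N_2}=0$ if $N_2$ does not exist.

\smallskip
\noindent\textbf{Case 1: $N_2$ exists.} Take $N=N_2$ and $N'=N_3$ in \eqref{eq:FQ}. Put
\[A=Q-\eps_2-\eps_3\in\Lambda'.\]
Then $A^2=K\cdot A=3-b$. The intersection numbers of $A$ with the components of $D$ are as follows.
\begin{itemize}
\item It is zero on $D_1,D_2,N_2,N_3$ and $T$.
\item It is $b-3$ on $D_3$, and $1$ on $N_1$ if $N_1$ exists.
\item It is positive on any other $(-3)$-curve $T'$.
\item It is $C\cdot(N_2+N_3+T)$ on a $(-2)$-curve $C\subseteq D^\circ$.
\end{itemize}

\emph{Suppose $b=4$.} By \eqref{eq:table} and \eqref{eq:sum}, $D_2+N_2$ and $D_3+N_3$ are connected components of $D$. So $d_2=\frac25$, $d_3=\frac47$ and $d_1<\frac1{35}$. Now \eqref{eq:noether} and \eqref{eq:upper} give
\[\tfrac{16}{35}<\sum_Td_T\le\tfrac{17}{35}.\]
So $\tau=1$. Since $d_T<\frac12$, the connected component of $T$ is a chain $[3,2^{(j)}]$. Since $d_T>\frac{16}{35}$, we have $j\ge5$.

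The divisor $D$ has eleven components, so $j\le6$. The chain does not contain $D_1$, since otherwise $d_1\ge\frac1{15}$. So $j=5$, all components are accounted for, and $N_1$ does not exist. By Lemma \ref{lem:tools}(3), $A$ is a $(-1)$-curve. It meets only $D_3$ and the $(-2)$-curve next to $T$, so it is good.

\emph{Suppose $b=3$.} Then $A=0$. By the list above, $D_1$, $T$, $D_2+N_2$ and $D_3+N_3$ are connected components of $D$. Their determinants are $2,3,5,5$. By Lemma \ref{lem:tools}(3), $G=F-E-D_1$ is a $(-1)$-curve. It meets $T$ twice, meets $D_1$ once, and is disjoint from $W=D-T-D_1$.

The discriminant group of the lattice spanned by $D$ contains $(\ZZ/5)^2$. The primitive closure of this lattice has corank one in $H_2(X;\ZZ)$, so its discriminant group is cyclic. Hence the index of the lattice in its primitive closure is divisible by $5$. The same holds for the lattice spanned by $W$, since $D_1$ and $T$ are orthogonal summands of determinant prime to $5$. So $X\setminus W$ has a connected cyclic cover of degree five.

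Apply Lemma \ref{lem:cover}(1) with $R=T+G+D_1$ and $P=T+4G+2D_1$. The preimage of $R$ is connected. So it is a cycle $T_0,G_0,T_1,G_1,\dots,T_4,G_4$, with a lift $C_i$ of $D_1$ attached to each $G_i$. The divisors
\[T_i+(2G_{i-1}+C_{i-1})+(2G_i+C_i),\qquad i\in\ZZ/5,\]
have square $1$. Those with $i=0$ and $i=2$ are disjoint, contrary to Lemma \ref{lem:cover}(1).

\smallskip
\noindent\textbf{Case 2: $N_2$ does not exist.} Then $N_1$ exists and $d_2=\frac13$. We have
\[d_3-d_{N_3}=b-2-(b-1)d_3\le\tfrac27,\]
so \eqref{eq:upper} gives $\tau=1$. Consider the ruling
\[F'=3E+2D_1+N_1+D_2,\qquad\deg F'=3e.\]
The curves $T$ and $N_3$ are vertical. The horizontal components of $D$ are $D_3$, with $F'\cdot D_3=3$, and the $(-2)$-curves $S\subseteq D^\circ$ adjacent to $N_1$. The latter are sections.

By \eqref{eq:fiber}, every $(-1)$-curve in the fiber of $T$ is minimal. By Lemma \ref{lem:type} it meets two components of square at most $-3$. As $D_2$ lies in another fiber, these are $T$ and $D_3$. Hence $d_T+d_3\le1-e$. If $b=4$, this contradicts \eqref{eq:noether}. So $b=3$.

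There is at most one section $S$ in $D$. Indeed, two sections $S,S'$ would give the ruling $2E+2D_1+2N_1+S+S'$ of degree $2e$. By \eqref{eq:fiber}, $T$ is horizontal for it, so $T$ meets $S$, say. The configuration $T+S+N_1+D_1+S'$ then gives $d_T\ge\frac12$ and $d_{N_1}\ge\frac12$. This contradicts $\Delta\cdot\Gamma<1$.

Take $N=N_1$ and $N'=N_3$ in \eqref{eq:FQ}, and put $G=Q-E$. Then $G^2=K\cdot G=-1$ and $F'\cdot G=0$. The class $G$ is zero on $D_1,D_2,N_1,N_3$ and $T$, and $G\cdot D_3=1$. For every other component $C$,
\[G\cdot C=C\cdot(N_1+N_3+T).\]
By Lemma \ref{lem:tools}(3), $G$ is a $(-1)$-curve. It meets $S$ if $S$ exists. By Lemma \ref{lem:twice}, $G\cdot D\ge3$, so $G$ meets a vertical component of $D$. That component is adjacent to $N_3$ or to $T$.

Since $G\cdot T=0$, the fiber of $G$ does not contain $T$. So it contains $N_3$ and has type (A), (B) or (C).
\begin{itemize}
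\item Type (B) is impossible, because $G\cdot N_3=0$.
\item In type (C), $G$ misses every section, so $G\cdot D=2$. This is impossible.
\item In type (A), let $G'$ be the other $(-1)$-curve. It misses $S$, because $S$ meets $G$. It meets $D_3$ at most once, because $D_3$ meets $G$ and $N_3$. So $G'$ is good.
\end{itemize}
This final contradiction proves the proposition.
\end{proof}

\subsection{Proof of realizability}\label{section:induction}

\begin{theorem}\label{thm:rational}
Every negative pair on a rational manifold is realizable.
\end{theorem}

\begin{proof}
We use induction on $b_2(X)$, and then on the number of components. All components are spheres by Lemma \ref{lem:forest}. By Lemma \ref{lem:add} and induction, we may assume $D_i^2\le-2$ for all $i$.

If $X=\CC\PP^2$, then $D$ is empty and $\omega$ is standard by the theorem of Gromov and Taubes \cite{Ta}. If $b_2(X)=2$, then for generic adapted $J$ the manifold is fibered by $J$-holomorphic spheres, and $D$ is empty or the negative section \cite{Mc,AM}. Then Lemma \ref{lem:base} applies.

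Suppose $b_2(X)\ge3$, and let $G$ be given by Proposition \ref{prop:key}. By Lemma \ref{lem:blowup}(1), it is enough to show that $G$ can be blown down and that the blowdown $(X',D')$ is realizable.

Suppose $a\cdot(K+D+2G)<0$ with $a\in\NN(X,D)$. Then $G$ does not meet a component $D_1$ twice, and it does not meet three components $D_1,D_2,D_3$. Otherwise $K+G+D_1$ or $K+2G+D_1+D_2+D_3$ would be effective by Corollary \ref{cor:adjoint}. So $G$ can be blown down. By \eqref{eq:blowdown} the blowdown is negative, so it is realizable by induction. The same conclusion holds if $G\cdot D\le1$.

In the remaining case $G$ meets a $(-2)$-curve $C$ and one other component. Choose $a\in\NN(X,D)$ with $a\cdot(K+D)<0$. The image $C'$ of $C$ is a sphere of square $-1$. By \eqref{eq:blowdown},
\begin{align*}
a'\cdot(K'+D'-C')&=a\cdot(K+D-C)<0,\\
a'\cdot(2K'+D')&=a\cdot(2K+D)<0.
\end{align*}
By the first inequality and induction, $(X',D'-C')$ is realizable. By the second inequality and Lemma \ref{lem:add}, so is $(X',D')$.
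\end{proof}

\section{From deformation equivalence to K\"ahler pairs}

To remove the deformation we use the relative inflation theorem of McDuff and Opshtein.

\begin{theorem}[{\cite[Theorem 1.2.12 and Corollary 1.2.13]{MO}}]\label{thm:MO}
Let $X$ be rational or ruled. Let $\omega_t$, $t\in[0,1]$, be symplectic forms for which $D$ is a symplectic divisor, and suppose $[\omega_0]=[\omega_1]$. Then there is a diffeomorphism $\phi$, isotopic to the identity, with $\phi(D)=D$ and $\phi^*\omega_1=\omega_0$.
\end{theorem}

\begin{lemma}\label{lem:equality}
A symplectic divisor with $[\omega]\cdot(K+D)\le0$ is realizable.
\end{lemma}

\begin{proof}
Since $[\omega]\cdot K<0$, the manifold is rational or ruled. If $K+D\ne0$, a small perturbation of $\omega$ makes the inequality strict. Then Theorem \ref{thm:irrational} or Theorem \ref{thm:rational} applies.

Suppose $K+D=0$. If $D$ is connected, the pair deforms to a K\"ahler pair by \cite[Theorem 1.3]{LM2}. Every K\"ahler class is negative on $2K+D=-D$.

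If $D$ is disconnected, each connected component $R$ defines a negative pair and satisfies $R\cdot(K+R)=0$. By Corollary \ref{cor:adjoint}, $X$ is irrational and $R\cdot F=1$. So there are two connected components, each containing a section. Adjunction then shows that $D$ consists of two disjoint tori. Every $(-1)$-curve outside $D$ meets $D$ once. For generic $J$ we can therefore blow down until $X$ is minimal, and conclude by Lemmas \ref{lem:base} and \ref{lem:blowup}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}]
In both theorems $[\omega]\cdot(2K+D)<0$, and the pair is realizable by Lemma \ref{lem:equality}. Apply Proposition \ref{prop:generic} with $a=[\omega]$. We obtain a deformation to a K\"ahler pair $(X,\omega_1,D)$ with $[\omega_1]=[\omega]$. Let $J_1$ be its complex structure.

We may assume that the crossings of $D$ are $\omega_1$-orthogonal. Indeed, near a crossing choose holomorphic coordinates with $D=\{z_1z_2=0\}$, a K\"ahler potential $\varphi$, and a cutoff function $\chi$ equal to $1$ near the origin. Replace $\varphi$ by a regularized maximum of $\varphi+\delta\chi\log|z|^2$ and $|z|^2-M$, with $\delta$ small and $M$ large. This gives a cohomologous K\"ahler form which is standard near the crossing.

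By Section \ref{section:pairs}, we may then make the crossings orthogonal along the whole deformation, and keep $D$ fixed. Theorem \ref{thm:MO} gives a diffeomorphism $\phi$. The integrable structure $\phi^*J_1$ is compatible with $\omega$ and makes $D$ holomorphic. It is projective because $h^{2,0}=0$. If $[\omega]\cdot(K+D)<0$, then no positive multiple of $K+D$ is effective, so $\lk(X\setminus D)=-\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ruled}]
By Theorem \ref{thm:main}, $X\setminus D$ is a smooth quasi-projective surface with $\lk=-\infty$. Keel and McKernan \cite[Theorem 1.1]{KM} proved that every such surface is dominated by some $\Sigma\times\CC$. The second statement is the theorem of Fujita, Miyanishi, Sugie and Russell, see \cite{Mi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orbifold}]
Let $\pi\colon X\to Y$ be the minimal resolution, with exceptional divisor $D$. It carries symplectic forms $\omega_\delta$, K\"ahler near $D$, with $[\omega_\delta]\to\pi^*[\omega]$ as $\delta\to0$ \cite[Theorem 3.3]{CFM}. Since
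\[\pi^*[\omega]\cdot(K+D)=-c_1(Y)\cdot[\omega]<0,\]
Theorem \ref{thm:main} applies for small $\delta$, after the crossings are made orthogonal. If $D$ is empty we use Theorem \ref{thm:absolute} instead.

By \cite{Ar}, $D$ contracts to give a projective surface $S$, and $S$ is homeomorphic to $Y$. Quotient singularities are determined by their resolution graphs \cite{Bri}, so $S$ and $Y$ have the same singularities. If $b_2(Y)=1$, then $\pi^*[\omega]$ is a positive multiple of the pullback of an ample class on $S$. Hence $-K_S$ is ample. The last three assertions are known for such surfaces, by \cite{Be}, \cite{GZ} and \cite{KM} respectively.
\end{proof}

We end by showing that a hypothesis on $K+cD$ with $c<\frac12$ is not enough. The example is a trigonal curve with too many vertical flexes.

\begin{example}\label{ex:half}
On the Hirzebruch surface $p\colon\mathbb F_2\to\PP^1$ consider the curve $x^3+g(t)=0$. Here $x$ is the fiber coordinate on $\mathcal O(2)$, and $g\in H^0(\mathcal O(6))$ has simple zeros. Near one zero of $g$, add a term $\delta\chi(t)x$, where $\chi$ is a cutoff function and $\delta$ is small. This gives a symplectic surface $C$ which is holomorphic near all its vertical tangencies. It has five triple and two simple tangencies with fibers.

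Take the union of $C$, the negative section, the five triply tangent fibers and one simply tangent fiber. Let $(X,D)$ be its normal crossing resolution. Then $F\cdot D=4$. So for $c<\frac12$, adding a large multiple of an area form pulled back by $p$ gives $[\omega]\cdot(K+cD)<0$.

Suppose $D$ were holomorphic for an integrable structure. Blowing down would give a curve $x^3+g_2x+g_3=0$ on $\mathbb F_2$ with the same tangencies along the six fibers. The section $g_2\in H^0(\mathcal O(4))$ would have five zeros, and so would vanish identically. Then no fiber could be simply tangent to the curve. Hence $(X,\omega,D)$ is not deformation equivalent to a K\"ahler pair.
\end{example}

\end{document}
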